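# Boolean Circuit Minimization is Σ₂ᵖ-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a Boolean circuit and an integer $k$, is there an equivalent circuit with at most $k$ gates? We prove that this problem is $\Sigma_2^p$-complete under deterministic polynomial-time many-one reductions. We also prove that recognizing minimum-size circuits is $\Pi_2^p$-complete, and that approximating the minimum size within some constant factor is $\Sigma_2^p$-hard. The results hold for single-output circuits of unrestricted depth over the De Morgan basis, the full binary basis and the monotone basis. The main tool is an exact reduction from multi-output to single-output circuit size.

## 1. Introduction

We study two problems.

- **Minimum Equivalent Circuit.** Given a circuit $C$ and an integer $k$, does some circuit with at most $k$ gates compute the same function?
- **Minimum Circuit** [19]. Given a circuit $C$, is it true that no circuit with fewer gates computes the same function?

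The first is in $\Sigma_2^p$ and the second is in $\Pi_2^p$. Aaronson [1] calls the first "one of the oldest problems in computer science" and asks whether it is $\Sigma_2^p$-complete.

### Previous results

Umans [23] proved $\Sigma_2^p$-completeness of minimization for DNFs. For general formulas, Hemaspaandra and Wechsung [10] proved hardness for parallel access to NP. Buchfuhrer and Umans [4] then proved $\Sigma_2^p$-completeness under Turing reductions, and Jaakkola [13] obtained many-one completeness in October 2026. These completeness proofs use the tree structure of formulas.

For circuits, Minimum Equivalent Circuit was known to be coNP-hard. Hemaspaandra and Schnoor [9] determine the bases for which this holds. The learning algorithm of Bshouty et al. [3] gives an $O(n/\log n)$-approximation in $\mathsf{ZPP}^{\mathsf{NP}}$ for circuits with $n$ inputs; see [1]. To my knowledge, $\Sigma_2^p$-hardness was open even under Turing reductions.

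When the input is a truth table, minimization lies in NP and is a different problem. Its multi-output version is NP-hard under randomized reductions, by Ilango, Loff and Oliveira [12].

### New results

A *monotone circuit* has only binary $\wedge$ and $\vee$ gates.

**Theorem 1.** There is an absolute constant $\varepsilon>0$ with the following property. For every language $L\in\Sigma_2^p$, a deterministic polynomial-time algorithm maps each string $x$ to a single-output monotone circuit $C$, with $s$ gates say, such that:

- if $x\in L$, some monotone circuit with at most $(1-\varepsilon)s$ gates is equivalent to $C$;
- if $x\notin L$, every circuit equivalent to $C$, with arbitrary gates of fan-in at most two, has at least $s$ binary gates.

**Corollary 2.** Fix any basis of gates of fan-in at most two that contains $\wedge$ and $\vee$. Count either all gates or only the binary gates. Under polynomial-time many-one reductions:

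1. Minimum Equivalent Circuit is $\Sigma_2^p$-complete.
2. Minimum Circuit is $\Pi_2^p$-complete.
3. Approximating the minimum size within a factor $1+\varepsilon$ is $\Sigma_2^p$-hard.

By part 3, there is no polynomial-time approximation scheme even with a SAT oracle, unless the polynomial hierarchy collapses to $\mathsf P^{\mathsf{NP}}$. The corollary includes and-inverter graphs, which correspond to $\{\wedge,\vee,\neg\}$ with free negations.

The proof rests on the following gadget:
$$B_4(g;y)=y_4\wedge(y_3\vee(y_2\wedge(y_1\vee g))).$$
For a list $h_1,\dots,h_n$ of functions, with repetitions allowed, define
$$\operatorname{Pack}(h_1,\dots,h_n)=z\vee\bigvee_{i=1}^n B_4(h_i;y^i).$$
Here $z$ and the four-variable blocks $y^1,\dots,y^n$ are fresh. Write $\operatorname{size}$ for circuit size over the full binary basis, defined precisely in Section 2.

**Theorem 3.** Let $g_1,\dots,g_m$ be nonconstant Boolean functions, and let $R\ge\max_i\operatorname{size}(g_i)$ be a positive integer. Let $F$ be Pack of the list containing each $g_i$ exactly $R$ times. Then
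$$\operatorname{size}(F)=\operatorname{size}(g_1,\dots,g_m)+5mR.$$

### Method and credit

The strategy comes from Myrisiotis's proof that ReLU network synthesis is $\Sigma_2^p$-complete [17]. There, as here, the graph is part of the witness, so the reduction must control every unintended graph. His solution is to attach more replicated blocks of fresh inputs than a candidate can afford to contaminate. One clean block forces the intended structure, from which a $\Sigma_2^p$ witness is read off.

In our setting the scarce resource is gates. Each gadget costs five gates. We show that it either costs a sixth gate or forces some node to compute its function $g$.

Several other ingredients are borrowed.

- The gate elimination uses Schnorr's subfunction count [20] and substitution of functions for variables, as in Blum [2]. Forcing structure with fresh variables also appears in [4, 5, 11].
- Requiring every gate of a known circuit as an output is an idea of [12].
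- The covering formulation, and the use of pseudorandom objects to create second-level gaps, follow Umans [22].
- The linear code in Section 5 hides a bit from any small set of nodes. Parity blocks play this role in [17], following [14].

## 2. Forcing a circuit to compute given functions

In this section a *circuit* is a directed acyclic graph whose nodes are variables and gates. Each gate has two incoming wires and computes an arbitrary binary operation. The number of gates is $|C|$. We write $\pm f$ for "$f$ or $\neg f$".

For nonconstant $g_1,\dots,g_m$, let $\operatorname{size}(g_1,\dots,g_m)$ be the least number of gates in a circuit that has, for each $i$, a node computing $\pm g_i$. The empty list has size $0$. Unary gates and constants can be absorbed into binary gates. Hence this quantity is a lower bound on the number of binary gates over any basis of fan-in at most two.

### 2.1 Substitutions

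Let $C$ be a circuit on disjoint sets of variables $X$ and $Y$. A *substitution* for $Y$ is a map $\sigma:\{0,1\}^X\to\{0,1\}^Y$. For a node or function $\nu$, put $\nu^\sigma(\xi)=\nu(\xi,\sigma(\xi))$. Relative to $\sigma$:

- a node is *constant* if $\nu^\sigma$ is constant;
- a gate is *dead* if it is constant or has a constant input;
- $\sigma$ is *admissible* if every nonconstant variable of $Y$ feeds only constant gates.

**Lemma 4.** Let $\sigma$ be admissible, with $d$ dead gates. Then some circuit on $X$ with $|C|-d$ gates has a node computing $\pm\nu^\sigma$ for every nonconstant node $\nu\notin Y$ of $C$.

*Proof.* Keep the variables of $X$, and process the nonconstant gates in topological order. By admissibility, each nonconstant input of such a gate lies outside $Y$, so it is already represented.

If the gate is dead, it has a constant input. It therefore computes $\pm$ its other input and needs no new gate. If it is not dead, both inputs are represented and one new gate suffices. ∎

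### 2.2 Tasks and gadgets

A *task* $(H,\mathcal G)$ consists of a nonconstant function $H$ and a finite set $\mathcal G$ of functions, each nonconstant on $H^{-1}(0)$. A circuit *solves* the task if it has the following *designated* nodes:

- an output node computing $\pm H$;
- for each $f\in\mathcal G$, a node that equals $f$ throughout $H^{-1}(0)$ or equals $\neg f$ throughout $H^{-1}(0)$.

Let $\operatorname{opt}(H,\mathcal G)$ be the least number of gates in such a circuit. In an optimal circuit, every gate that is not designated has an outgoing wire.

Put $B_2(g;y_1,y_2)=y_2\wedge(y_1\vee g)$. Then $B_4$ is the composition of two copies of $B_2$, on the *layers* $\{y_1,y_2\}$ and $\{y_3,y_4\}$. The *passing value* of $y_i$ is $0$ for odd $i$ and $1$ for even $i$.

For Lemmas 5–8, fix a task $(H,\mathcal G)$ on variables $X$, and a function $g$ of $X$ that is nonconstant on $H^{-1}(0)$. Let
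$$F=H\vee B_\ell(g;y),\qquad \ell\in\{2,4\},$$
with fresh *gadget variables* $y_1,\dots,y_\ell$. Since $F(\xi,0)=H(\xi)$, the pair $(F,\mathcal G)$ is a task. Let $C$ be an optimal circuit for it.

No gadget variable is designated. To see this, choose $\xi$ with $H(\xi)=g(\xi)=0$. Then $F(\xi,y)=0$ whenever $y$ is zero or a unit vector. Each designated node takes a single value on these points, while each $y_i$ takes both values. Also, $F$ depends on every gadget variable, so each has an outgoing wire.

**Lemma 5.** Let $\sigma$ be an admissible substitution for a set $Y$ of gadget variables. Suppose that $(F^\sigma,\mathcal G)$ is a task, and let $d$ be the number of dead gates.

(a) No designated node is constant. Hence every constant gate has an outgoing wire.

(b) The circuit of Lemma 4 solves $(F^\sigma,\mathcal G)$. Hence $|C|\ge\operatorname{opt}(F^\sigma,\mathcal G)+d$.

(c) If $\sigma$ assigns constants to all of $Y$, then $d$ is at least the number of wires leaving $Y$.

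*Proof.* If $F^\sigma(\xi)=0$, then $(\xi,\sigma(\xi))\in F^{-1}(0)$. The functions in $\mathcal G$ do not involve $Y$. So after substitution the designated nodes meet the requirements of $(F^\sigma,\mathcal G)$, and in particular they are nonconstant. None lies in $Y$. This proves (a) and (b).

For (c), suppose $w$ wires leave $Y$. Let $Z$ be the set of gates all of whose ancestor variables lie in $Y$. These gates are constant, so by (a) at least $w+|Z|$ wires start in $Y\cup Z$. Exactly $2|Z|$ of them end in $Z$.

The remaining wires end at dead gates outside $Z$. These gates are distinct, because a gate with both inputs in $Y\cup Z$ belongs to $Z$. Thus $d\ge |Z|+(w-|Z|)=w$. ∎

**Lemma 6.** Suppose each $y_i$ has exactly one outgoing wire, ending at a gate $\gamma_i$.

(a) The gates $\gamma_1,\dots,\gamma_\ell$ are distinct.

(b) Assign constants to some gadget variables, and let $U$ index the others. This assignment extends to an admissible substitution for all gadget variables under which $\gamma_i$ is constant for every $i\in U$.

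(c) Under this substitution, any $\gamma_i$ that is fed by a constant gate is constant.

*Proof.* (a) Suppose $\gamma_i=\gamma_j$ with $i<j$. Then the four settings of $(y_i,y_j)$ yield at most two different subfunctions of $F$. Restrict to $H=0$ and consider three settings:

1. both variables pass;
2. $y_j$ passes and $y_i$ does not;
3. $y_j$ does not pass.

The first subfunction varies with $\xi\in H^{-1}(0)$, and the other two do not. If $j=i+1$, the second and third take opposite values when all other gadget variables pass. If $j>i+1$, the second depends on $y_{i+1}$ and the third does not. So there are three different subfunctions, a contradiction.

(b) Since $F$ depends on $y_i$, the operation at $\gamma_i$ is a bijection in $y_i$ for at least one value of its other input. Let $c_i$ be an output that is attainable at the opposite value of that input. Then, whatever the other input is, some choice of $y_i$ makes $\gamma_i=c_i$.

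Given $\xi$, make these choices for $i\in U$ in topological order of the gates $\gamma_i$. A later choice cannot affect an earlier gate, because $y_i$ feeds only $\gamma_i$. This defines an admissible substitution.

(c) If $i\in U$, use (b). Otherwise both inputs of $\gamma_i$ are constant. ∎

**Lemma 7.** $\operatorname{opt}(H\vee B_2(g;y),\mathcal G)\ge\operatorname{opt}(H,\mathcal G)+3$.

*Proof.* If at least three wires leave $\{y_1,y_2\}$, set both variables to $0$ and apply Lemma 5(b,c).

Otherwise apply Lemma 6 with $y_2=0$ and $U=\{1\}$. Then $F^\sigma=H$, the gate $\gamma_1$ is constant, and $\gamma_2$ is dead. An outgoing wire of $\gamma_1$ ends either at a third dead gate or at $\gamma_2$. In the latter case $\gamma_2$ is constant, and an outgoing wire of $\gamma_2$ ends at a third dead gate. Apply Lemma 5(b). ∎

### 2.3 The forcing lemma

**Lemma 8.**
$$\operatorname{opt}(H\vee B_4(g;y),\mathcal G)\ \ge\ \min\{\operatorname{opt}(H,\mathcal G)+6,\ \operatorname{opt}(H,\mathcal G\cup\{g\})+5\}.$$

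*Proof.* Suppose first that some $y_i$ has at least two outgoing wires. Then at least three wires leave its layer. Give that layer its passing values. This turns $F$ into $H\vee B_2(g;\cdot)$ on the other layer. Lemmas 5 and 7 give $|C|\ge\operatorname{opt}(H,\mathcal G)+3+3$.

Now suppose that each $y_i$ has exactly one outgoing wire. Put $\Gamma=\{\gamma_1,\dots,\gamma_4\}$. Lemma 6 provides two substitutions:

- $\sigma_1$ sets $y_4=0$ and makes $\gamma_1,\gamma_2,\gamma_3$ constant;
- $\sigma_2$ sets $y_2=y_3=0$ and makes $\gamma_1,\gamma_4$ constant.

Under either one, $F$ becomes $H$ and all four gates of $\Gamma$ are dead.

Call a wire from $\Gamma$ to a gate outside $\Gamma$ an *exit*. Under either substitution, Lemmas 5(a) and 6(c) and acyclicity give the following rule.

> (∗) From any constant gate there is a nonempty path whose internal nodes are constant gates of $\Gamma$ and whose last node is a dead gate outside $\Gamma$.

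*Claim.* If, under $\sigma_1$ or $\sigma_2$, two different exits start at constant gates, then $|C|\ge\operatorname{opt}(H,\mathcal G)+6$.

If the two exits end at different gates, these and $\Gamma$ are six dead gates. If they end at the same gate $\pi$, then $\pi$ is constant. Applying (∗) to $\pi$ gives a later dead gate outside $\Gamma$, so there are again six. Lemma 5(b) proves the claim.

Each gate of $\Gamma$ has at most one incoming wire from $\Gamma$. So $\Gamma$ induces a forest of trees directed away from their roots.

Suppose there are at least two trees. Some $\gamma_j$ lies in a different tree from $\gamma_1$, and one of $\sigma_1,\sigma_2$ makes both gates constant. By (∗), each of these two trees has an exit starting at a constant gate. The claim applies.

Suppose there is one tree. Choose $\sigma\in\{\sigma_1,\sigma_2\}$ that makes its root constant. All of $\Gamma$ is then constant. Hence no gate of $\Gamma$ is designated, and there is at least one exit. If there are at least two exits, the claim applies.

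The remaining case is one tree with exactly one exit. There are at least five dead gates, namely $\Gamma$ and the endpoint of the exit. Let $P$ be the input of the root other than its gadget variable. The node $P$ precedes all of $\Gamma$ and is not a gadget variable, so it computes a function of $X$ alone.

The exit carries a value $Q(P(\xi),y)$, for some function $Q$ of five bits. Every path from a gadget variable to the output uses the exit. So for each fixed $\xi\in H^{-1}(0)$, the nonconstant function $F(\xi,\cdot)=B_4(g(\xi);\cdot)$ is a function of this one bit. Therefore
$$B_4(g(\xi);\cdot)=\pm Q(P(\xi),\cdot),$$
where the sign may depend on $\xi$.

The functions $B_4(0;\cdot)$ and $B_4(1;\cdot)$ are different. They are not complementary, since both vanish at $0$. Thus $P(\xi)$ determines $g(\xi)$ on $H^{-1}(0)$. As $g$ takes both values there, either $P=g$ throughout $H^{-1}(0)$ or $P=\neg g$ throughout $H^{-1}(0)$.

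Finally, $P^\sigma=P$ is nonconstant, so the circuit of Lemma 4 contains $\pm P$. That circuit solves $(H,\mathcal G\cup\{g\})$ with at most $|C|-5$ gates. ∎

**Proposition 9.** Let $h_1,\dots,h_n$ be nonconstant, and let $F=\operatorname{Pack}(h_1,\dots,h_n)$. Any circuit containing all the $h_i$ can be extended to compute $F$ with $5n$ further monotone gates. Conversely, there is a set $J\subseteq\{1,\dots,n\}$ with
$$\operatorname{size}(F)\ge 5n+(n-|J|)+\operatorname{size}(h_j:j\in J).\tag{1}$$

*Proof.* For the upper bound, each gadget takes four gates, and one more OR gate attaches it.

For (1), put $F_i=z\vee\bigvee_{j\le i}B_4(h_j;y^j)$. Every $h_j$ is nonconstant on $F_i^{-1}(0)$, because this set contains all inputs whose fresh variables are zero.

Start from $\operatorname{size}(F)=\operatorname{opt}(F_n,\varnothing)$, and apply Lemma 8 for $i=n,\dots,1$. Put $i$ in $J$ when the second term attains the minimum. This gives
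$$\operatorname{size}(F)\ge5|J|+6(n-|J|)+\operatorname{opt}(z,\{h_j:j\in J\}).$$
Set $z=0$ in an optimal circuit for the last task. Lemma 4 gives a circuit that is no larger and contains $\pm h_j$ for every $j\in J$. ∎

*Proof of Theorem 3.* Apply Proposition 9 with $n=mR$. The upper bound is immediate, since negations can be absorbed into gates. In (1), each $g_i$ with no copy indexed by $J$ contributes $R\ge\operatorname{size}(g_i)$ to $n-|J|$. This pays for computing it separately. So the last two terms of (1) sum to at least $\operatorname{size}(g_1,\dots,g_m)$. ∎

## 3. From determining sets to circuit size

A set $S$ of nodes of a circuit *determines* a function $t$ if $t$ is a function of the values of the nodes in $S$. Nodes include variables.

**Proposition 10.** Let $D$ be a circuit over $\{\wedge,\vee,\neg\}$. Let $o_1,\dots,o_k$ be distinct nodes of $D$, with $k\ge1$, and put $t=o_1\vee\dots\vee o_k$. In polynomial time one can construct a single-output monotone circuit $C$ with the following properties. Its number $s$ of gates is at most a constant times the number of nodes of $D$, and:

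(a) if $t$ is the OR of some $k'\le k$ nodes of $D$, then $C$ has an equivalent monotone circuit with $s-(k-k')$ gates;

(b) if no set of fewer than $k$ nodes of $D$ determines $t$, then the function computed by $C$ has size $s$.

*Proof.* We first build a monotone circuit $\Lambda$ whose gates compute distinct functions.

*Step 1: dual-rail simulation* (as in [6]). Replace each variable $x_i$ by two variables $x_i^1,x_i^0$. Represent each node $\nu$ of $D$ by a pair $\nu^1,\nu^0$:

- for $\nu=a\wedge b$, put $\nu^1=a^1\wedge b^1$ and $\nu^0=a^0\vee b^0$;
- for an OR gate, use the dual rule;
- for a NOT gate, exchange the two members of the pair.

Add gates computing $V=\bigwedge_i(x_i^0\vee x_i^1)$. For every node $\nu$ of $D$, add the gate $\hat\nu=V\wedge\nu^1$.

Call an assignment *proper* if $x_i^1=x_i$ and $x_i^0=\neg x_i$ for some input $x$ of $D$. On proper assignments, every node built so far is constant or is $\pm$ a node of $D$. Moreover $\hat\nu=\nu$ on them.

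*Step 2: distinct gates.* In topological order, replace each gate $a\circ b$ by the three gates $(a\vee e)\circ(b\vee e')$, using two fresh variables $e,e'$ each time. The last of the three gates keeps the old name. Let $e_1,\dots,e_r$ be all the fresh variables. Setting them to zero restores the computation of Step 1.

*Step 3: an error flag.* With one more fresh variable $e_0$, add the formula
$$E=e_0\vee e_1\vee\dots\vee e_r\vee\bigvee_i(x_i^0\wedge x_i^1),$$
evaluating all ORs from left to right.

This completes $\Lambda$. Let $g_1,\dots,g_\ell$ be the functions of its gates in topological order, and define
$$T=E\vee\hat o_1\vee\dots\vee\hat o_k.$$
We need three facts.

**(F1)** *The functions $g_i$ and the variables of $\Lambda$ are nonconstant and pairwise distinct, even up to negation.*

All of them are $0$ on the all-zero input and $1$ on the all-one input. So none is constant and no two are complementary.

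Consider a triple of gates from Step 2. When all variables other than its $e,e'$ are zero, the triple computes $e$, $e'$ and $e\circ e'$. So its gates differ from each other. They also differ from the gates of earlier triples, which depend on neither $e$ nor $e'$. None is a variable: the third depends on two variables, and each of the first two can equal $1$ when its own fresh variable is $0$.

The OR gates of $E$ are the only gates depending on $e_0$. They depend on strictly increasing sets of at least two variables. The AND gates of $E$ depend on disjoint pairs of variables and on no $e_j$. This proves (F1).

**(F2)** *If $t=\nu_1\vee\dots\vee\nu_{k'}$, then $T=E\vee\hat\nu_1\vee\dots\vee\hat\nu_{k'}$.*

This is clear when $E=1$. When $E=0$, all $e_j$ vanish and no pair $(x_i^0,x_i^1)$ equals $(1,1)$. If some pair is $(0,0)$, then $V=0$ and both sides vanish. Otherwise the assignment is proper and both sides equal $t$.

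**(F3)** *If a set $S$ of nodes of $\Lambda$ determines $T$, then some set of at most $|S|-1$ nodes of $D$ determines $t$.*

The function $T$ depends on $e_0$, so $S$ contains $e_0$ or an OR gate of $E$. Restrict to proper assignments with $e_0=\dots=e_r=0$. That node becomes zero. Every other node becomes a constant or $\pm$ a node of $D$, and $T$ becomes $t$. This proves (F3).

Now put $n=\ell+k$ and
$$F=\operatorname{Pack}(g_1,\dots,g_\ell,\underbrace{T,\dots,T}_{k}).$$
Let $C$ consist of $\Lambda$, the $k$ OR gates computing $T$, and the $5n$ gates of Proposition 9. It computes $F$ with $s=6n$ gates, which is linear in the number of nodes of $D$. Part (a) follows from (F2).

For (b), we first show that
$$\operatorname{size}(g_1,\dots,g_\ell,T)\ge\ell+k.\tag{2}$$
In any circuit for these functions, mark one node computing $\pm g_i$ for each $i$. By (F1), these are $\ell$ distinct gates.

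Trace backwards from a node computing $\pm T$, stopping at marked gates and at variables. Suppose we meet $j$ unmarked gates and $j'$ stopping nodes. The traced graph is connected and has $2j$ edges and $j+j'$ vertices, so $j'\le j+1$.

The stopping nodes are, up to negation, nodes of $\Lambda$, and they determine $T$. By (F3) and the hypothesis of (b), $j'\ge k+1$. Hence $j\ge k$, which proves (2).

Next take the set $J$ from Proposition 9, and an optimal circuit for the list entries indexed by $J$. Add the missing $g_i$ in topological order, using one gate for each. If no copy of $T$ is indexed by $J$, add $T$ using $k$ gates. In total we add at most $n-|J|$ gates.

By (2), the last two terms of (1) therefore sum to at least $n$. Thus $\operatorname{size}(F)\ge6n=s$. ∎

## 4. Encoding a Σ₂ᵖ sentence

We reduce from the standard $\Sigma_2^p$-complete problem [16, 24]: given a circuit $\varphi$, decide whether
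$$\exists u\in\{0,1\}^p\ \forall v\quad\varphi(u,v)=1.\tag{3}$$

The construction takes three ingredients:

- an alphabet $A=\{0,1\}^\kappa$ of constant size;
- a circuit of binary XOR gates computing a linear map $r:\mathbb F_2^M\to\mathbb F_2^N$;
- a circuit $\operatorname{Bad}(w,v)$ over $\{\wedge,\vee,\neg\}$, where $w\in A^N$.

Define a circuit $D$ on the variables $c_1,\dots,c_N$, $w$, $v$ and $m_1,\dots,m_M$. It contains the circuit for Bad and a constant-size circuit on $w_j$ for each predicate $[w_j\ne b]$, where $b\in A$. It contains the circuit for $r(m)$, with every gate $a\oplus a'$ replaced by $(a\wedge\neg a')\vee(\neg a\wedge a')$. Finally, it contains the gates computing
$$a_{j,b}=c_j\vee\big((r_j(m)\wedge\operatorname{Bad})\wedge[w_j\ne b]\big),\qquad f_i=m_i\wedge\operatorname{Bad},$$
for all $j\le N$, $b\in A$ and $i\le M$.

Take $k=N+M$, with distinguished nodes $c_1,\dots,c_N,f_1,\dots,f_M$. Their OR is
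$$t=c_1\vee\dots\vee c_N\vee(\operatorname{Bad}\wedge[m\ne0]).$$

**Lemma 11.**

(a) Suppose $b^*\in A^N$ has the following property: whenever $\operatorname{Bad}(w,v)=1$ and $m\ne0$, some $j$ has $r_j(m)=1$ and $w_j\ne b^*_j$. Then $t$ is the OR of the $N$ nodes $a_{j,b_j^*}$.

(b) Suppose that for every $w$ there is a $v$ with $\operatorname{Bad}(w,v)=1$. Then every set of nodes determining $t$ has at least $N+M$ elements.

*Proof.* (a) Since $r(0)=0$, each $a_{j,b}$ implies $t$. Conversely, suppose $t=1$. Either some $c_j=1$, or $\operatorname{Bad}=1$ and $m\ne0$. In both cases some $a_{j,b^*_j}$ equals $1$.

(b) Let $S$ determine $t$. The function $t$ depends on $c_j$, and the only nodes depending on $c_j$ are $c_j$ and the nodes $a_{j,b}$. For each $j$, pick one of these from $S$. The $N$ picked nodes are distinct.

Put $w_j=b$ if $a_{j,b}$ was picked, and choose $w_j$ arbitrarily if $c_j$ was picked. Choose $v$ with $\operatorname{Bad}(w,v)=1$. Fix this $w$ and $v$, and fix $c=0$. As functions of $m$, all picked nodes now vanish, while $t=[m\ne0]$.

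Every node of $D$ is now constant or has one of the forms
$$\lambda(m),\qquad\neg\lambda(m),\qquad\lambda(m)\wedge\neg\lambda'(m),$$
where $\lambda,\lambda'$ are linear forms over $\mathbb F_2$. In each case, the single equation $\lambda(m)=0$ ensures that the node has the same value at $m$ as at $0$.

If $|S|-N<M$, the equations for the unpicked nodes of $S$ have a common solution $m\neq0$. All nodes of $S$ then agree at $m$ and $0$, but $t$ does not. This is a contradiction. ∎

**Proof of Corollary 2, parts 1 and 2.** Take
$$A=\{0,1\},\qquad N=p,\qquad M=1,\qquad r_j(m)=m_1,\qquad \operatorname{Bad}(w,v)=\neg\varphi(w,v).$$
If $u$ witnesses (3), then $\operatorname{Bad}(w,v)=1$ implies $w\ne u$. So Lemma 11(a) applies with $b^*=u$. If (3) is false, Lemma 11(b) applies.

Proposition 10 now produces a monotone circuit $C$ with $s$ gates. If (3) is true, an equivalent monotone circuit has $s-1$ gates. If (3) is false, every equivalent circuit has at least $s$ binary gates.

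Thus $\varphi\mapsto(C,s-1)$ reduces (3) to Minimum Equivalent Circuit, and $\varphi\mapsto C$ reduces its complement to Minimum Circuit. The upper bounds follow by guessing a smaller circuit and checking equivalence universally. ∎

## 5. A linear gap

The saving in Proposition 10 is $M$ gates. To prove Theorem 1, we make $M$ proportional to the size of $D$. We use two standard results.

**Fact A (Spielman [21]).** There is a constant $\delta>0$ such that, for every sufficiently large $N$, one can construct in time $\operatorname{poly}(N)$ a circuit of $O(N)$ XOR gates with the following properties. It computes a linear map $r:\mathbb F_2^M\to\mathbb F_2^N$ with $M\ge\delta N$, and $r(m)$ has at least $\delta N$ ones for every $m\ne0$.

The block lengths in [21] grow geometrically. Intermediate lengths are obtained by padding with copies of a coordinate and decreasing $\delta$. We may assume that $1/\delta$ is an integer. Since $r$ is injective, $M\le N$.

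**Fact B (Guruswami and Sudan [7]).** For every constant $\alpha>0$ there are a constant alphabet $A=\{0,1\}^\kappa$ and polynomial-time computable codes $\operatorname{Enc}:\{0,1\}^p\to A^q$, with $q=\operatorname{poly}(p)$, having the following property. Given $y\in A^q$, one can list in polynomial time all $u$ such that $\operatorname{Enc}(u)$ agrees with $y$ in at least $\alpha q$ positions.

Reed–Solomon codes concatenated with Hadamard codes have this property when $|A|\ge2/\alpha$; see also [8]. The fields involved have polynomial size, so decoding is deterministic.

**Proof of Theorem 1.** Apply Fact B with $\alpha=\delta^2/4$. Let $N=qW$, where $W$ is chosen below, and take $r$ from Fact A.

*The circuit Bad.* Split $w\in A^N$ into $q$ blocks of length $W$. Call a symbol *popular* in a block if it occurs there at least $\delta W/2$ times. Each block has at most $2/\delta$ popular symbols. The circuit has two stages.

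The first stage computes the $q|A|$ bits recording which symbols are popular in which blocks. The sum of $W$ bits can be computed with $O(W)$ full adders [15, 18] and then compared with a constant. So this stage has $O(N)$ gates.

The second stage reads only these bits and the variables $v$. It performs three steps.

1. It forms words $y^1,\dots,y^{2/\delta}\in A^q$. The $i$th symbol of $y^a$ is the $a$th popular symbol of block $i$, or a fixed default if there is no such symbol.
2. It list-decodes these words and joins the lists. It pads the result with zero strings to a list $u^1,\dots,u^h$ of fixed polynomial length.
3. With $v=(v^1,\dots,v^h)$, it outputs
$$\operatorname{Bad}(w,v)=\bigwedge_{i=1}^h\neg\varphi(u^i,v^i).$$

The second stage has a polynomial-time constructible circuit that does not depend on $W$. Choose $W=\operatorname{poly}(|\varphi|)$ at least as large as its number of nodes, and large enough for Fact A. Then the circuit $D$ of Section 4 has $O(N)$ nodes. Proposition 10 gives a monotone circuit $C$ with $s\le KN$ gates, where $K$ is an absolute constant.

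*Suppose (3) is false.* For any $w$, each listed string $u^i$ has some $v^i$ with $\varphi(u^i,v^i)=0$. So Lemma 11(b) applies. By Proposition 10(b), every circuit equivalent to $C$ has at least $s$ binary gates.

*Suppose $u$ witnesses (3).* Let $b^*\in A^N$ repeat each symbol of $\operatorname{Enc}(u)$ exactly $W$ times. We claim that $\operatorname{Bad}(w,v)=1$ implies that $w$ agrees with $b^*$ in fewer than $\delta N$ positions.

Assume they agree in at least $\delta N$ positions. The blocks $i$ in which $\operatorname{Enc}(u)_i$ is not popular contribute at most $\delta N/2$ agreements in total. So $\operatorname{Enc}(u)_i$ is popular in at least $\delta q/2$ blocks. By averaging, some $y^a$ agrees with $\operatorname{Enc}(u)$ in at least
$$\frac{\delta q/2}{2/\delta}=\alpha q$$
positions. Then $u$ is on the list. Since $u$ is a witness, $\operatorname{Bad}(w,v)=0$. This proves the claim.

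For $m\ne0$, the word $r(m)$ has at least $\delta N$ ones. So if $\operatorname{Bad}(w,v)=1$, some $j$ has $r_j(m)=1$ and $w_j\ne b^*_j$. Lemma 11(a) and Proposition 10(a) give an equivalent monotone circuit with
$$s-M\le s-\delta N\le(1-\delta/K)s$$
gates. This proves Theorem 1 with $\varepsilon=\delta/K$. ∎

Part 3 of Corollary 2 follows because $(1+\varepsilon)(1-\varepsilon)s<s$.

**Scope.** The functions constructed here have polynomially many variables, so the reduction does not give hardness for truth-table minimization. We also make no claim for bases such as NAND alone, which lack one of the two monotone gates.

## References

1. S. Aaronson. Oracles are subtle but not malicious. CCC 2006. arXiv:cs/0504048.
2. N. Blum. A Boolean function requiring $3n$ network size. *Theoret. Comput. Sci.* 28, 1984.
3. N. Bshouty, R. Cleve, R. Gavaldà, S. Kannan, C. Tamon. Oracles and queries that are sufficient for exact learning. *J. Comput. Syst. Sci.* 52, 1996.
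4. D. Buchfuhrer, C. Umans. The complexity of Boolean formula minimization. *J. Comput. Syst. Sci.* 77, 2011.
5. M. Carmosino, N. Dang, T. Jackman. Simple circuit extensions for XOR in PTIME. STACS 2026. arXiv:2511.16903.
6. L. Goldschlager. The monotone and planar circuit value problems are log space complete for P. *SIGACT News* 9, 1977.
7. V. Guruswami, M. Sudan. List decoding algorithms for certain concatenated codes. STOC 2000.
8. V. Guruswami. *List Decoding of Error-Correcting Codes.* LNCS 3282, Springer, 2004.
9. E. Hemaspaandra, H. Schnoor. Minimization for generalized Boolean formulas. IJCAI 2011. arXiv:1104.2312.
10. E. Hemaspaandra, G. Wechsung. The minimization problem for Boolean formulas. *SIAM J. Comput.* 31, 2002.
11. R. Ilango. Constant depth formula and partial function versions of MCSP are hard. FOCS 2020.
12. R. Ilango, B. Loff, I. C. Oliveira. NP-hardness of circuit minimization for multi-output functions. CCC 2020.
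13. R. Jaakkola. Propositional formula minimization is $\Sigma_2^p$-complete under many-one reductions. arXiv:2610.34516, 2026.
14. Koriche, Lagniez, Tran, 2026, Definition 4 and Lemma 2, as quoted in [17].
15. D. Muller, F. Preparata. Bounds to complexities of networks for sorting and for switching. *J. ACM* 22, 1975.
16. L. Stockmeyer. The polynomial-time hierarchy. *Theoret. Comput. Sci.* 3, 1976.
17. D. Myrisiotis. The complexity of ReLU network synthesis from a parameter multiset. arXiv preprint, November 2026.
18. I. Wegener. *The Complexity of Boolean Functions.* Wiley–Teubner, 1987.
19. C. Papadimitriou. *Computational Complexity*, Chapter 17. Addison-Wesley, 1994.
20. C. P. Schnorr. Zwei lineare untere Schranken für die Komplexität Boolescher Funktionen. *Computing* 13, 1974.
21. D. Spielman. Linear-time encodable and decodable error-correcting codes. *IEEE Trans. Inform. Theory* 42, 1996.
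22. C. Umans. Hardness of approximating $\Sigma_2^p$ minimization problems. FOCS 1999.
23. C. Umans. The minimum equivalent DNF problem and shortest implicants. *J. Comput. Syst. Sci.* 63, 2001.
24. C. Wrathall. Complete sets and the polynomial-time hierarchy. *Theoret. Comput. Sci.* 3, 1976.
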